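# Moving magnetic droplets exist at every speed and frequency below the spin-wave band

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the planar Landau–Lifshitz equation with uniaxial anisotropy λ has an exponentially localized solitary wave of speed c ≠ 0 and frequency ω if and only if ω + c²/4 < λ. This establishes the moving droplets of easy-axis ferromagnets, and the solitary waves of the isotropic ferromagnet, throughout their parameter range. Existence follows from a general theorem on rotation-invariant potentials. That theorem also gives planar traveling waves at every subsonic speed for easy-plane ferromagnets in a field and for the cubic–quintic Schrödinger equation.

## 1. Introduction

The Landau–Lifshitz equation with anisotropy λ ∈ ℝ and applied field b ∈ ℝ is

$$\partial_t m+m\times\big(\Delta m+(\lambda m_3+b)e_3\big)=0,\qquad m:\mathbb R\times\mathbb R^2\to S^2 .$$

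Write z = (x,y), and let $R_\vartheta$ be the rotation about $e_3$. The map $m=R_{(\omega+b)t}\,u(x-ct,y)$ is a solution exactly when

$$\Delta u+|\nabla u|^2u+c\,u\times u_x+(\lambda u_3-\omega)(e_3-u_3u)=0. \tag{1}$$

A nonconstant localized solution with c ≠ 0 and $u\to e_3$ is a *moving droplet*. There is no Galilean invariance, so these waves cannot be obtained from standing ones.

### Previous results

Moving droplets were observed numerically by Piette and Zakrzewski [PZ] for λ > 0, and by Cooper [C] for λ = 0. Hoefer and Sommacal [HS] computed the two-parameter family and identified its expected range, the region ω + c²/4 < λ below the spin-wave band. Rigorous constructions such as [GS] concern c = 0, where symmetry reduces (1) to an ODE. I know of no earlier existence proof for c ≠ 0.

The strongest related theorems concern two other planar models.

* **Gross–Pitaevskii.** Mariş [M] proved existence at every subsonic speed for general Schrödinger nonlinearities in dimensions at least three, leaving the plane open. Chiron and Mariş [CM] treated general planar nonlinearities without prescribing the speed. Bellazzini and Ruiz [BR] obtained almost every speed for Gross–Pitaevskii, and noted that their method adapts to other nonlinearities. Gui, Lai, Qin and Wei [GLQW] recently obtained every subsonic speed for Gross–Pitaevskii.
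* **Easy-plane ferromagnet without field** (λ = −1, ω = b = 0). Lin and Wei [LW] treated small speeds. Juneman, Li and Wei [JLW] recently obtained every c ∈ (0,1).

### New results

**Theorem 1.** Let λ, ω ∈ ℝ and c ≠ 0. Equation (1) has a smooth nonconstant solution with $u-e_3$ and ∇u decaying exponentially if and only if

$$\omega+c^2/4<\lambda .$$

**Theorem 2.**

(a) Let λ = −1, |b| < 1 and ω = −b. For every $0<c<\sqrt{1-b^2}$, equation (1) has a smooth nonconstant solution with $\int|\nabla u|^2+(u_3-b)^2<\infty$.

(b) Let $f\in C^\infty([0,\infty))$ satisfy f(1) = 0, f′(1) < 0 and f(s) → −∞ as s → ∞. Then

$$\Delta u+icu_x+f(|u|^2)u=0\quad\text{in }\mathbb R^2$$

has a smooth bounded nonconstant solution with $\int|\nabla u|^2+(|u|-1)^2<\infty$ for every $c\in(0,\sqrt{-2f'(1)})$ outside an explicit null set. This set is finite if f is a polynomial. It is **empty if f is concave**, in particular for the cubic–quintic nonlinearity $f(s)=(1-s)(s-s_0)$, $s_0<1$.

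The planar existence theorems of [JLW] and [GLQW] are the special cases b = 0 and f(s) = 1 − s. We do not use them. We make no claim about dynamical stability, or about the exceptional speeds in (b).

### Method

We use the scheme of Alves, Wang and Shen [AWS]. They modify the principal part of a quasilinear equation for large |u| and solve the modified problem variationally. They then bound the critical level uniformly, and deduce an $L^\infty$ estimate showing that the modification is inactive.

We apply this scheme one derivative higher. The Dirichlet integrand is modified where |∇u| > n, which restores compactness. A uniform level bound then gives $\|\nabla u\|_\infty\le C$ independently of n.

To solve the modified problem we treat y as time and minimize an action at prescribed energy, following Alessio and Montecchiari [AM]. Struwe's monotonicity argument [S] is applied to this auxiliary energy rather than to c, so no speed is lost. Superquadratic regularization goes back to Sacks and Uhlenbeck [SU]. A quartic regularization and the threshold 8π appear in [JLW]. Stability of one-dimensional limits is used in [BR, GLQW, JLW]; Section 6 replaces the model-specific classification of these limits by a continuation argument.

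We use two classical facts besides standard elliptic estimates.

* **Unique continuation** [A]. Suppose that a vector-valued $w\in W^{2,2}_{loc}$ satisfies |Δw| ≤ C(|w| + |∇w|) on a connected open set. If w vanishes on an open subset, then w ≡ 0. Extending by zero, the same holds if w has zero Cauchy data on a segment.
* **Harmonic spheres** [SU, L]. A nonconstant finite-energy harmonic map $v:\mathbb R^2\to S^2$ is a rational function of z or of $\bar z$, and $\frac12\int|\nabla v|^2\ge4\pi$.

## 2. The general theorem

Let M be $S^2$ or ℂ, with curvature κ = 1 or 0. Let i be the rotation by π/2 in TM, so that iv = u × v on $T_uS^2$. Let Ω(v,w) = ⟨iv,w⟩ be the area form.

Use geodesic polar coordinates (r,θ) about $e_3$ or 0. The metric is $dr^2+g(r)^2d\theta^2$, where g = sin r on I = (0,π), or g = r on I = (0,∞). Put $G(r)=\int_0^rg$.

Let $W\in C^\infty(M)$ depend only on r. We study

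$$(\Delta u)^\top+c\,iu_x=\nabla W(u),\qquad u:\mathbb R^2\to M, \tag{2}$$

where ⊤ denotes tangential projection. Assume that

$$W(r_0)=W'(r_0)=0<W''(r_0),$$

where either $r_0\in I$, or $M=S^2$ and $r_0=0$. Points with $r=r_0$ are called *vacua*. Define

$$a=\frac{G-G(r_0)}{g},\qquad h=\frac{2W}{a^2},\qquad U=W-\frac{c^2a^2}{2}=\frac{a^2}{2}(h-c^2),\qquad c_*^2=\lim_{r\to r_0}h .$$

Thus $c_*^2=W''(r_0)$ if $r_0>0$, and $c_*^2=4W''(0)$ if $r_0=0$.

**Theorem 3.** Let $0<c<c_*$, and assume:

**(R)** $c^2$ is not a critical value of h on $I\setminus\{r_0\}$.

If M = ℂ, assume also that $W'(r)>c^2r/4$ for large r. Then (2) has a smooth bounded nonconstant solution with

$$\int_{\mathbb R^2}|\nabla u|^2+|r(u)-r_0|^2<\infty .$$

If $r_0=0$, then $u-e_3$ and its derivatives decay exponentially.

**Existence in Theorem 1.** Reflecting x, we may assume c > 0. Take $W=\frac\lambda2(1-u_3^2)-\omega(1-u_3)$ and $r_0=0$. Then $c_*^2=4(\lambda-\omega)$. With $\sigma=1+u_3$,

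$$h-c^2=\lambda\sigma^2-2\omega\sigma-c^2 .$$

This polynomial is negative at σ = 0 and positive at σ = 2. It therefore has no double root, and (R) holds.

**Proof of Theorem 2.** For (a), take $W=\frac12(u_3-b)^2$. Then $c_*^2=1-b^2$ and $h=\sin^2r$, whose only critical value on I is 1.

For (b), take $W=\frac12\int_{r^2}^1f$ and $r_0=1$. With $s=r^2$,

$$h=4s\,q(s),\qquad q(s)=-\int_0^1(1-t)f'\big(1+t(s-1)\big)\,dt .$$

The exceptional speeds are those for which $c^2$ is a critical value of h. They form a null set by Sard's theorem, and a finite set if f is a polynomial. If f is concave, then q′ ≥ 0, so dh/ds > 0 wherever h > 0. ∎

Sections 3–6 prove Theorem 3. Section 7 proves the nonexistence part of Theorem 1.

### A neighborhood of the vacua

Since $c<c_*$, we can fix small d, η > 0 with the following properties. The set $N=\{|r-r_0|\le2d\}$ is a disc if $r_0=0$, and an annulus avoiding the poles otherwise. On N,

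$$W\ge\eta(r-r_0)^2,\qquad c|a|\le(1-\eta)\sqrt{2W}, \tag{3}$$

$$(r-r_0)U'\ge\eta(r-r_0)^2\ \text{ if }r_0>0,\qquad g'>0,\quad gW'-\frac{c^2g^2}{4g'}\ge\eta G\ \text{ if }r_0=0. \tag{4}$$

The form $\alpha=(G-G(r_0))\,d\theta$ is smooth on N, and dα = Ω. By (3),

$$c|\alpha(v)|\le(1-\eta)\big(\tfrac12|v|^2+W\big). \tag{5}$$

## 3. Modifying the principal part

Fix a smooth χ: [0,∞) → [0,1] with χ = 0 on [0,1] and χ = 1 on [2,∞). For a small absolute constant δ > 0, chosen in Lemma 4, define

$$F(0)=0,\qquad F'(t)=\exp\Big(\delta\int_0^t\frac{\chi(s)}s\,ds\Big),\qquad p=2+2\delta .$$

Then F(t) = t for t ≤ 1, F′ ≥ 1, and 0 ≤ tF″ ≤ δF′. For t ≥ 2, F′ is a multiple of $t^\delta$.

Put $F_K(t)=K^2F(t/K^2)$ and $F_\infty(t)=t$. The modified equation is

$$\big(\operatorname{div}(A\nabla u)\big)^\top+c\,iu_x=\nabla W(u),\qquad A=F_K'(|\nabla u|^2). \tag{6}$$

A solution with $\|\nabla u\|_\infty\le K$ solves (2).

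**Lemma 4.** For K < ∞, weak solutions of (6) in $W^{1,p}_{loc}$ are smooth. For entire solutions, bounds on u and ∇u give a $C^{1/2}$ bound on ∇u. This bound is uniform in K ∈ (0,∞], and under replacing (c,W) by $(c/\mu,W/\mu^2)$ with μ ≥ 1. For solutions of (2), all higher derivatives are then bounded too.

*Proof.* The argument is the one used in [SU]. Since p > 2, u is continuous. Write (6) as

$$-\operatorname{div}(A\nabla u)=\kappa A|\nabla u|^2u+c\,iu_x-\nabla W .$$

For a small vector τ, put $w=u(\cdot+\tau)-u$ and $\mathsf V^2=1+|\nabla u|^2+|\nabla u(\cdot+\tau)|^2$. For a cutoff ζ near a point $z_0$, set

$$X=\int\zeta^2\mathsf V^{p-2}|\nabla w|^2,\qquad Y=\int\zeta^2\mathsf V^p|w|^2,\qquad Z=\int(\zeta^2+|\nabla\zeta|^2)\mathsf V^{p-2}|w|^2 .$$

Testing the difference of the equations for u(·+τ) and u with $\zeta^2w$ gives X ≤ C(Y+Z). Next test the equation for u with $(u-u(z_0))\zeta^2|w|^2$, and do likewise for u(·+τ). This gives

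$$Y\le C(\operatorname{osc}u)(X+Y+Z)+CZ .$$

On a small disc we conclude that $X\le CZ\le C|\tau|^2$. So $u\in W^{2,2}_{loc}$, and

$$\Delta u+\frac{2F_K''}{F_K'}\sum_{j,k}\langle\partial_ju,\partial_{jk}u\rangle\,\partial_ku=-\kappa|\nabla u|^2u+A^{-1}(\nabla W-c\,iu_x).$$

The right side lies in $L^4_{loc}$. The second term on the left is bounded by $2\delta|\nabla^2u|$. Fix δ so small that the Calderón–Zygmund inequality lets us invert this perturbation of Δ by a Neumann series in both $L^2$ and $L^4$. After localization we obtain $u\in W^{2,4}_{loc}\subset C^{1,1/2}_{loc}$, with the stated uniformity. Schauder theory gives the rest. ∎

Locally, (6) is the Euler–Lagrange equation of $\int\frac12F_K(|\nabla u|^2)+W+c\,\tilde\alpha(u_x)$, where $d\tilde\alpha=\Omega$. Its second variation along a compactly supported tangent field ξ is

$$Q_u(\xi)=\int A\Big(|D\xi|^2-\kappa\sum_j\Omega(\xi,\partial_ju)^2\Big)+2F_K''\langle\nabla u,D\xi\rangle^2+\nabla^2W(\xi,\xi)+c\,\Omega(\xi,D_x\xi),$$

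where D is the covariant derivative.

Call an entire solution *almost stable* if there is a horizontal line such that $Q_u(\xi)\ge0$ for all $\xi\in C^1_c$ supported off that line. The form $Q_u$ involves only u and ∇u. Hence almost stability passes to $C^1_{loc}$ limits, by projecting test fields onto the tangent planes of the approximating maps.

## 4. Periodic solutions of the modified equation

Fix a large integer n. Take K = n and 𝕋 = ℝ/nℤ.

### States and paths

A *state* is a pair $(\gamma,P)\in C(\mathbb T,M)\times\mathbb R$. Set

$$B(\gamma,P)=\int_{\mathbb T}\big(\tfrac12F_n(|\gamma'|^2)+W(\gamma)\big)dx+cP,$$

with B = +∞ if $\gamma\notin W^{1,p}$. The function B is lower semicontinuous.

A state is *trivial* if $\gamma\in W^{1,p}$ is a loop in N, contractible in N, and $P=\int\alpha(\gamma')\,dx$. By (3), (5) and the Sobolev inequality on unit intervals, trivial states satisfy

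$$B\ge\eta\int_{\mathbb T}\big(\tfrac12|\gamma'|^2+W(\gamma)\big)dx\ge\eta'\max|r(\gamma)-r_0|^2, \tag{7}$$

with η′ > 0 independent of n. Put $\varepsilon_0=\eta'd^2$. A trivial state with $B\le\varepsilon_0$ then lies in $\{|r-r_0|\le d\}$.

A *path* consists of a map $u\in W^{1,p}(\mathbb T\times(0,T);M)$ and an absolutely continuous function P on [0,T] with

$$P'(y)=\int_{\mathbb T}\Omega(u_y,u_x)\,dx .$$

Its state (u(·,y),P(y)) depends continuously on y. Write B(y) for the value of B at this state, and set

$$\mathcal K(y)=\frac12\int_{\mathbb T}\big(F_n(|\nabla u|^2)-F_n(|u_x|^2)\big)dx\ge0 .$$

Stokes' theorem applies to these maps by smooth approximation. It has two consequences for a path starting at a trivial state.

* **(S1)** As long as u stays in N, every state with B < ∞ is trivial.
* **(S2)** If $\gamma=u(\cdot,y)\in W^{1,p}$ is a contractible loop in N, then $P(y)-\int\alpha(\gamma')\in4\pi\mathbb Z$.

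For (S2), cap both ends of the cylinder by discs in N. The difference is then the integral of Ω over a map from a sphere to M.

**Lemma 5.** Let $(\gamma_k,P_k)\to(\gamma,P)$, where each $(\gamma_k,P_k)$ has $B\le\varepsilon_0$ and lies on a path starting at a trivial state. If infinitely many of these states are trivial, so is the limit. If the limit is trivial, so are all but finitely many of them.

*Proof.* The $\gamma_k$ are bounded in $W^{1,p}$. So $\int\alpha(\gamma_k')\to\int\alpha(\gamma')$ along any subsequence lying in N. Together with (7), this proves the first claim.

If the limit is trivial, it lies in $\{|r-r_0|\le d\}$, since it has $B\le\varepsilon_0$. For large k, $\gamma_k$ is then a contractible loop in N, and $P_k-\int\alpha(\gamma_k')\to0$. Apply (S2). ∎

Let $0<\varepsilon<\varepsilon_0$. A path is *ε-admissible* if its initial state is trivial, its final state is not trivial, and B ≤ ε at both ends. By (S1), such a path leaves N. It is *tight* if moreover B > ε on (0,T). Define

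$$S_\varepsilon=\int_0^T\big(\mathcal K+(B-\varepsilon)_+\big)dy,\qquad m_n(\varepsilon)=\inf S_\varepsilon ,$$

where the infimum is over ε-admissible paths of any duration T. The function $m_n$ is nonnegative and nonincreasing.

*Every admissible path contains a tight subpath.* Indeed, Lemma 5 splits the compact set {y : B(y) ≤ ε} into two closed sets, the trivial and the nontrivial times. Take the first nontrivial time and the last trivial time before it.

On a tight path,

$$S_\varepsilon=\int_0^T(\mathcal K+B-\varepsilon)\,dy=\iint\big(\tfrac12F_n(|\nabla u|^2)+W(u)\big)+\int_0^T(cP-\varepsilon)\,dy. \tag{8}$$

### The uniform level bound

**Lemma 6.** There is $m_*<\infty$ such that $m_n(\varepsilon)\le m_*$ for all large n and all $\varepsilon\in(0,\varepsilon_0)$. If $M=S^2$, we can take $m_*<4\pi$.

*Proof.* Fix a vacuum e. We construct a smooth path that equals e for large |x|, starts at (e,0), and ends with B < 0. For large n it can be regarded as a path on 𝕋 with |∇u| ≤ n. Its final state is nontrivial by (7). We may then take

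$$m_*=\int\big(\tfrac12\|u_y\|_{L^2_x}^2+B_+\big)dy .$$

For M = ℂ, let γ run once clockwise around the circle $r=r_0$, over an interval of length ℓ. Interpolate linearly from e to γ. The final value of B is $O(1/\ell)-c\pi r_0^2$, which is negative for large ℓ.

For $M=S^2$, let Σ be an orientation-preserving inverse stereographic projection with Σ(0) = e. Let ζ be a cutoff equal to 1 on {|z| ≤ 1} and supported in {|z| < 2}. For small ρ > 0, take

$$u(z)=\Sigma\big(\rho\,\zeta(z)/z\big),\qquad -2\le y\le2 .$$

On the unit disc,

$$\Omega(u_x,u_y)=|u_x|^2=|u_y|^2=\frac{4\rho^2}{(\rho^2+|z|^2)^2}.$$

Outside it, |∇u| = O(ρ). Also $|W(u)|\le C\rho^2/(\rho^2+|z|^2)$. Hence $P(y)\le C\rho^2$ for all y, and P(y) ≤ −π for y ≥ 0. In particular B(2) < 0.

Let $E(y)=\int(\frac12|u_x|^2+|W(u)|)\,dx$. Then $B_+\le E+C\rho^2$ for all y. For 0 ≤ y ≤ ρ we have E(y) ≥ 1/(Cρ) ≥ πc, so $B_+\le E-\pi c$ there. Therefore

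$$m_*\le4\pi+C\rho^2\log(1/\rho)-\pi c\rho<4\pi$$

for small ρ. ∎

### Minimizers

**Proposition 7.** For every large n there are $0<\varepsilon_n<\min(\varepsilon_0,1/n)$, $T_n>0$, and a smooth entire solution $u_n$ of (6) with K = n, with the following properties.

1. $u_n$ is n-periodic in x, and even about each line $y\in T_n\mathbb Z$.
2. On $\mathbb T\times[0,T_n]$, with a suitable P, it is a tight $\varepsilon_n$-admissible path.
3. $Q_{u_n}(\xi)\ge0$ for ξ supported in $\mathbb T\times(0,T_n)$.
4. For $0\le y\le T_n$,

$$\int_{\mathbb T}A|\partial_yu_n|^2dx=\mathcal K+B-\varepsilon_n,\qquad\text{and}\qquad\int_0^{T_n}\!\!\int_{\mathbb T}A|\partial_yu_n|^2\le m_*. \tag{9}$$

*Proof.* Constants in this proof may depend on n. Choose $\varepsilon=\varepsilon_n$ in the stated range at which the monotone function $m=m_n$ is differentiable.

*Step 1: bounded duration.* Let $\epsilon_k\downarrow\varepsilon$ with $\epsilon_k<\varepsilon_0$. Take an ε-admissible path with $S_\varepsilon\le m(\varepsilon)+\epsilon_k-\varepsilon$. It is also $\epsilon_k$-admissible. Let $(v_k,P_k)$ be a subpath that is tight at level $\epsilon_k$, parametrized by $[0,t_k]$. Then

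$$m(\epsilon_k)+(\epsilon_k-\varepsilon)t_k\le S_{\epsilon_k}(v_k,P_k)+(\epsilon_k-\varepsilon)t_k\le m(\varepsilon)+\epsilon_k-\varepsilon .$$

Thus $t_k$ is bounded, and $\limsup S_{\epsilon_k}(v_k,P_k)\le m(\varepsilon)$.

*Step 2: a minimizer.* By (5) and (7), $P_k(0)$ is bounded, so $|P_k|\le C+\iint|\nabla v_k|^2$. Since W is bounded below, (8) gives

$$\iint F_n(|\nabla v_k|^2)\le C+C\iint|\nabla v_k|^2 .$$

The function $F_n$ grows like $t^{p/2}$ with p > 2. Hence $\nabla v_k$ is bounded in $L^p$, and $P_k$ is bounded. The two end loops are bounded in $W^{1,p}(\mathbb T)$, because $B\le\epsilon_k$ there.

Extend $v_k$ beyond both ends, independently of y, to a fixed cylinder. Along a subsequence, $t_k\to t$ and $v_k$ converges uniformly and weakly in $W^{1,p}$. We have t > 0, because $v_k$ starts in $\{|r-r_0|\le d\}$ and leaves N.

The 2×2 minors of $\nabla v_k$ converge weakly in $L^{p/2}$. So $P_k$ converges uniformly and the limit is a path. By Lemma 5 and lower semicontinuity, it is ε-admissible.

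Take a tight subpath (u,P) of the limit. The right side of (8) is lower semicontinuous on compact subintervals of (0,t). The integrands $\mathcal K+B-\epsilon_k$ of the $v_k$ are nonnegative, so restricting them to a subinterval does not increase their integrals. Hence $S_\varepsilon(u,P)\le m(\varepsilon)$. Thus (u,P) is a tight minimizer, which we parametrize by [0,T].

*Step 3: first variation up to the boundary.* Let w be a smooth ambient vector field on 𝕋 × [0,T], not required to vanish at the ends. Let $u^s$ be the nearest-point projection of u + sw onto M. By Stokes' theorem, $u^s$ is a path with

$$P^s(y)=P(y)+\int_0^s\!\!\int_{\mathbb T}\Omega(\partial_\sigma u^\sigma,u^\sigma_x)\,dx\,d\sigma$$

whenever B(y) < ∞. For such y,

$$|B^s(y)-B(y)|\le C|s|\,(1+|B(y)|).$$

On (0,T), the negative part $(B^s-\varepsilon)_-$ is therefore O(|s|), and it vanishes unless 0 < B − ε ≤ C|s|. Its integral is o(|s|).

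At each end, attach the homotopy $\sigma\mapsto u^\sigma$ between the old and the new end loop, traversed in time $|s|^{1/2}$. On these pieces, 𝒦 and $(B-\varepsilon)_+$ are O(|s|), so they cost $O(|s|^{3/2})$. The resulting path has the original end states, so it is admissible. Therefore

$$\int_0^T(\mathcal K^s+B^s-\varepsilon)\,dy\ge m(\varepsilon)-o(|s|).$$

The left side equals m(ε) at s = 0, so its derivative vanishes there. Thus u is a weak solution of (6) with Neumann conditions at both ends. Repeated even reflection gives an entire weak solution, which is smooth by Lemma 4. This proves properties 1 and 2.

*Step 4: stability and the energy identity.* Small smooth variations supported in 𝕋 × (0,T) preserve tightness and the end states. This proves property 3.

Taking the scalar product of (6) with $u_y$ gives

$$\operatorname{div}\big(A\langle\nabla u,u_y\rangle\big)-\partial_y\big(\tfrac12F_K(|\nabla u|^2)+W\big)=c\,\Omega(u_y,u_x). \tag{10}$$

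Hence $\int_{\mathbb T}A|u_y|^2dx-\mathcal K-B$ is constant in y. At y = 0 we have $u_y=0$. Also B(0) = ε, since B is now continuous and the path is tight. This gives the identity in (9). The inequality follows from (8) and Lemma 6. ∎

Call the lines $y\in2T_n\mathbb Z$ *quiet lines*, and the other symmetry lines *turning lines*. By (7), on a quiet line

$$\partial_yu_n=0,\qquad |r(u_n)-r_0|\le d,\qquad\int_{\mathbb T}\big(\tfrac12|\partial_xu_n|^2+W(u_n)\big)dx\le\frac1{\eta n}. \tag{11}$$

## 5. The $L^\infty$ estimate

**Proposition 8.** The maps $u_n$ and their gradients are uniformly bounded. In particular, $u_n$ solves (2) for large n.

*Proof.* If M = ℂ, then

$$\tfrac12\operatorname{div}(A\nabla|u_n|^2)=A|\nabla u_n|^2+rW'(r)-c\langle i\partial_xu_n,u_n\rangle\ge rW'(r)-c^2r^2/4 .$$

Evaluating at a maximum of $|u_n|$ bounds $u_n$ uniformly.

Suppose that $\mu_n=\max|\nabla u_n|=|\nabla u_n(z_n)|\to\infty$ along a subsequence. Put $v_n(z)=u_n(z_n+z/\mu_n)$. This map solves (6) with parameters $k_n=n/\mu_n$, $c/\mu_n$ and $W/\mu_n^2$. By Lemma 4 we may assume that

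$$v_n\to v\ \text{ in }C^1_{loc},\qquad|\nabla v|\le|\nabla v(0)|=1,\qquad k_n\to k\in[0,\infty].$$

Since $u_n$ leaves N, (11) gives $\mu_nT_n\ge d$. So a compact set meets a bounded number of rescaled period cells. The double integral in (9) is scale invariant, so $\int F'_{k_n}(|\nabla v_n|^2)|\partial_yv_n|^2$ is bounded on compact sets.

If k > 0, then v is a smooth solution of (6) with K = k, c = 0 and W = 0.

If k = 0, then $F'_{k_n}(|\nabla v_n|^2)\to\infty$ wherever ∇v ≠ 0. This forces $v_y\equiv0$. Moreover $F'_{k_n}(t)/F'_{k_n}(1)\to t^\delta$ uniformly on [0,1]. Dividing the equation by $F'_{k_n}(1)$ shows that $|v_x|^{2\delta}v_x$ is parallel along v. So v(x) is a unit-speed geodesic.

*Step 1: the rescaled quiet lines leave every compact set.* Otherwise (11) gives ∇v = 0 on a horizontal line. This is impossible if k = 0.

If k > 0, then v is a harmonic map near every zero of ∇v. By unique continuation, the interior of {∇v = 0} is nonempty and closed. So v is constant, a contradiction.

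Only one turning line lies between consecutive quiet lines. Passing to a subsequence, it either escapes to infinity or converges. Thus

$$\int|v_y|^2\le m_*,\qquad\text{or}\qquad v\text{ is even about a horizontal line and }\int|v_y|^2\le2m_*. \tag{12}$$

Moreover, off at most one line, each compact set carries only fields with $Q_{v_n}\ge0$ once n is large. If k > 0, v is therefore almost stable.

*Step 2: geodesics are excluded.* In ℂ there is no bounded nonconstant geodesic. On $S^2$, consider a great circle γ(x) of speed s > 0, with constant unit normal ν. The second variation along φ(x,y)ν is a positive multiple of

$$\int|\nabla\varphi|^2-s^2\varphi^2 .$$

This is negative for a suitable φ supported in any given half-plane. Passing to the limit in $Q_{v_n}/F'_{k_n}(1)$ thus excludes k = 0.

So k > 0. Since $v_y$ is uniformly continuous and square integrable, it tends to zero at infinity. Every limit of translates of v to infinity is then a bounded almost stable geodesic, hence a constant. Therefore ∇v → 0 at infinity.

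*Step 3: v is conformal and harmonic.* The tensor $A\langle\partial_jv,\partial_lv\rangle-\frac12F_k(|\nabla v|^2)\delta_{jl}$ is divergence free. In complex notation this reads $\partial_{\bar z}\Phi=-\partial_z\tau$, where

$$\Phi=A\big(|v_x|^2-|v_y|^2-2i\langle v_x,v_y\rangle\big),\qquad\tau=A|\nabla v|^2-F_k(|\nabla v|^2)\ge0 .$$

By Step 2, τ has compact support and Φ → 0 at infinity. The Cauchy transform and Liouville's theorem give

$$\Phi(z)=\frac1{\pi z^2}\int\tau+O(|z|^{-3}).$$

In particular $|v_x|\le|v_y|+C/|z|$ for large |z|. Hence, as R → ∞,

$$\int_{R<|z|<2R}|\operatorname{Im}\Phi|\le2\int_{R<|z|<2R}|v_y|\big(|v_y|+C/|z|\big)\longrightarrow0 .$$

By the expansion of Φ, the left side tends to a positive multiple of $\int\tau$. So τ ≡ 0, and then Φ ≡ 0. By convexity of $F_k$, τ ≡ 0 forces A ≡ 1. Thus v is a nonconstant weakly conformal harmonic map, and $\frac12\int|\nabla v|^2=\int|v_y|^2<\infty$.

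*Step 4: conclusion.* If M = ℂ, this contradicts Liouville's theorem. If $M=S^2$, then v is rational and $\int|v_y|^2\ge4\pi>m_*$. By (12), v is even about a line. On that line $v_y=0$, so $v_x=0$ by conformality. A nonconstant rational function cannot be constant on a line. ∎

## 6. A solution of finite energy

Let $y_n>0$ be the first height at which $u_n$ reaches $\{|r-r_0|=2d\}$, say at $z_n=(x_n,y_n)$. A subsequence of $u_n(z_n+\cdot)$ converges in $C^\infty_{loc}$ to a solution u of (2). This solution and all its derivatives are bounded, and

$$|r(u(0))-r_0|=2d. \tag{13}$$

The translated quiet lines leave every compact set. Otherwise, by (11), u would have the Cauchy data of a vacuum on a line. Unique continuation would then contradict (13).

It follows that $y_n\to\infty$, that u is almost stable, and that

$$\int_{\mathbb R^2}|u_y|^2\le2m_*. \tag{14}$$

For $0\le y\le y_n$, the states of $u_n$ are trivial by (S1). So (7) and (9) give

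$$\eta\int_{\mathbb T}\big(\tfrac12|\partial_xu_n|^2+W(u_n)\big)dx\le\varepsilon_n+\int_{\mathbb T}|\partial_yu_n|^2dx .$$

Integrate over $[y_n-\ell,y_n]$, let n → ∞, and then let ℓ → ∞. We obtain

$$u(\{y\le0\})\subset N,\qquad\int_{\{y<0\}}|\nabla u|^2+|r-r_0|^2<\infty. \tag{15}$$

It remains to extend this control to all directions.

### Identities

Let $J=\langle u_x,\partial_\theta\rangle+c(G-G(r_0))$. This is a smooth function on ℝ², and (2) gives

$$J_x+\partial_y\langle u_y,\partial_\theta\rangle=0 .$$

Away from the poles, $J=g^2\theta_x+cga$, and (2) reads

$$\Delta r=gg'|\nabla\theta|^2+cg\theta_x+W',\qquad\operatorname{div}(g^2\nabla\theta)+cg\,r_x=0. \tag{16}$$

Put $\beta=2gg'\nabla\theta+(cg,0)$ and $V=W''+(gg')'|\nabla\theta|^2+cg'\theta_x$. The second variation along $\varphi\,\partial_r+\psi\,\partial_\theta$ has density

$$|\nabla\varphi|^2+g^2|\nabla\psi|^2+2\varphi\,\beta\cdot\nabla\psi+V\varphi^2. \tag{17}$$

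Both $(r_x,\theta_x)$ and $(r_y,\theta_y)$ solve the linearized system

$$\Delta\varphi=\beta\cdot\nabla\psi+V\varphi,\qquad\operatorname{div}(g^2\nabla\psi+\beta\varphi)=0. \tag{18}$$

If $r_0=0$, then (2) and (4) give, wherever u ∈ N,

$$\Delta G(u)=g'|\nabla u|^2+c\langle u_x,\partial_\theta\rangle+gW'\ge\eta\,G(u). \tag{19}$$

### One-dimensional limits

Let 𝓛 be the set of $C^\infty_{loc}$ limits of translates $u(z_k+\cdot)$ with $|z_k|\to\infty$. By (14), each γ ∈ 𝓛 depends only on x. Along γ, both J and $H=\frac12|\gamma'|^2-W(\gamma)$ are constant.

Each γ ∈ 𝓛 is almost stable. Test with ξ(x)ζ(y), where ζ varies slowly and is supported off the exceptional line. This shows that the one-dimensional second variation of γ is nonnegative.

**Lemma 9.** Suppose that γ ∈ 𝓛 maps a half-line into N. If $r_0>0$, suppose also that J = 0. Then γ is a constant vacuum.

*Proof.* When J = 0, we have gθ′ = −ca away from the poles. Since a′ = 1 − ag′/g, equation (16) then gives

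$$r''=U'(r),\qquad H=\tfrac12r'^2-U(r). \tag{20}$$

Let w = G(γ) if $r_0=0$, and $w=(r-r_0)^2$ if $r_0>0$. By (19), or by (4) and (20), w″ ≥ ηw on the half-line. Being bounded and nonnegative, w tends to zero along it. Hence $r\to r_0$ and γ′ → 0. So J = H = 0 in both cases.

Suppose that γ is not a constant vacuum. By (20), U(r) ≥ 0 along γ. Since U → −∞ at any pole that is not a vacuum, γ stays away from such poles. Also γ never meets a vacuum, because H = 0 would force γ′ = 0 there. So polar coordinates are valid on all of ℝ, and r is nonconstant.

We claim that r′ has no zero. In one dimension, (17) equals

$$\varphi'^2+(V-\beta_1^2/g^2)\varphi^2+(g\psi'+\beta_1\varphi/g)^2 .$$

Given a compactly supported φ, choose ψ so that the last square vanishes on an interval containing the support. Then cut ψ off over a length ℓ, at cost O(1/ℓ). It follows that

$$\mathfrak q(\varphi)=\int\varphi'^2+(V-\beta_1^2/g^2)\varphi^2\ge0 .$$

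By (18) and $g^2\theta''+\beta_1r'=J'=0$, the bounded function r′ solves the Euler–Lagrange equation of 𝔮.

Suppose that $r'(x_0)=0$. Let $\zeta_\ell$ equal 1 on $[x_0,x_0+\ell]$ and decrease linearly to 0 at $x_0+2\ell$. Let $\varphi_\ell=r'\zeta_\ell$ on $[x_0,x_0+2\ell]$, and $\varphi_\ell=0$ elsewhere. Then

$$\mathfrak q(\varphi_\ell)=\int r'^2\zeta_\ell'^2\to0,\qquad\mathfrak q(\varphi_\ell,\varphi)=-r''(x_0)\varphi(x_0)$$

for each fixed test function φ and large ℓ. The Cauchy–Schwarz inequality for 𝔮 gives $r''(x_0)=0$. Then r′ ≡ 0, a contradiction. This proves the claim.

So r is strictly monotone and bounded. At the other end of ℝ it converges to some $r_1\in I\setminus\{r_0\}$, with r′, r″ → 0. By (20), $U(r_1)=U'(r_1)=0$. Equivalently, $h(r_1)=c^2$ and $h'(r_1)=0$, contrary to (R). ∎

### Continuation along quadrants

Let $\Lambda=|r(u)-r_0|+|\nabla u|$. This is a Lipschitz function on ℝ².

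If $r_0>0$, the density (17) at a constant vacuum is

$$|\nabla\varphi|^2+g^2|\nabla\psi|^2+2cg\,\varphi\psi_x+c_*^2\varphi^2 .$$

It is positive definite in (∇φ,∇ψ,φ), because $c<c_*$. Fix $d_1\in(0,d]$ such that (17) is uniformly positive definite wherever $\Lambda\le d_1$. If $r_0=0$, put $d_1=d$.

A *quadrant* is a product of two closed half-lines.

**Lemma 10.** Let $r_0>0$, and suppose that $\Lambda\le d_1$ on a quadrant 𝒬. Then there is a constant $J_\infty$ such that

$$\int_{\mathcal Q}|J-J_\infty|^2\le C\int_{\mathcal Q}|u_y|^2,$$

with C independent of 𝒬.

*Proof.* Take $(\varphi,\psi)=(r_y,\theta_y)$. Test (18) with $(\zeta^2\varphi,\zeta^2\psi)$, where ζ is Lipschitz, compactly supported, and zero outside 𝒬. Positive definiteness and Young's inequality give

$$\int\zeta^2\big(|\nabla\psi|^2+\varphi^2\big)\le C\int|\nabla\zeta|^2|u_y|^2 .$$

By (16), $(J_y,-J_x)=g^2\nabla\psi+\beta\varphi$. On 𝒬, take $\zeta=\min\{\operatorname{dist}(z,\partial\mathcal Q),(\ell-|z|)_+\}$ and let ℓ → ∞. Then

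$$\int_{\mathcal Q}\operatorname{dist}(z,\partial\mathcal Q)^2|\nabla J|^2\le C\int_{\mathcal Q}|u_y|^2 .$$

Foliate 𝒬 by rays parallel to its bisector and starting on ∂𝒬. At arclength s along such a ray, the distance to ∂𝒬 is $s/\sqrt2$. On almost every ray, J therefore has a limit $J_\infty$, and Hardy's inequality gives

$$\int_0^\infty|J-J_\infty|^2ds\le4\int_0^\infty s^2|\partial_sJ|^2ds .$$

Since J is constant on each element of 𝓛, we have ∇J → 0 at infinity. So $J_\infty$ is the same on all these rays. Integrating over the rays proves the lemma. ∎

Call a quadrant *good* if $\Lambda\le d_1/2$ on it and, when $r_0>0$, J is square integrable on it.

**Lemma 11.** For all large R the following holds. If a quadrant $\mathcal Q\subset\{|z|\ge R\}$ contains a good quadrant and $\Lambda\le d_1$ on 𝒬, then 𝒬 is good.

*Proof.* If $r_0>0$, the good subquadrant forces $J_\infty=0$ in Lemma 10. Hence

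$$\int_{\mathcal Q}J^2\le C\int_{\{|z|\ge R\}}|u_y|^2. \tag{21}$$

Suppose that the lemma fails along $R_k\to\infty$. Then there are such quadrants $\mathcal Q_k$ and points $z_k\in\mathcal Q_k$ with $\Lambda(z_k)>d_1/2$. Each $\mathcal Q_k$ contains a quadrant with vertex $z_k$.

A subsequence of $u(z_k+\cdot)$ therefore converges to some γ ∈ 𝓛 that maps a half-line into N. If $r_0>0$, it has J = 0 by (14) and (21). By Lemma 9, γ is a constant vacuum. This contradicts $\Lambda(z_k)>d_1/2$. ∎

### Proof of Theorem 3

By (15), Λ → 0 at infinity in the lower half-plane, and J is square integrable there. So for large R we have $\Lambda\le d_1/2$ on {y ≤ −R}, and both quadrants {±x ≥ R, y ≤ −R} are good.

Enlarge these quadrants upward in steps of length $d_1/(2\operatorname{Lip}\Lambda)$. After each step $\Lambda\le d_1$, so Lemma 11 shows that the enlarged quadrant is good. Thus {±x ≥ R, y ≤ t} is good for every t.

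The bound (21) is uniform in t, so {x ≥ R, y ≥ R} is good as well. Enlarge this quadrant to the left in the same way. We conclude that $\Lambda\le d_1/2$ outside the square $[-R,R]^2$, and that $J\in L^2(\mathbb R^2)$ if $r_0>0$. By (13), u is nonconstant.

*Case $r_0=0$.* Apply the maximum principle to (19) on each of the four half-planes {±x ≥ R} and {±y ≥ R}. It shows that the bounded function G(u) decays exponentially. By interpolation, so do all derivatives of u.

*Case $r_0>0$.* Put $w=r-r_0$. Substituting $g\theta_x=J/g-ca$ into (16) gives, outside the square,

$$\Delta w=U'(r)+O(|J|+|u_y|).$$

Let $\zeta_0$ be a cutoff that vanishes on the square and equals 1 near infinity. Test the equation with $\zeta_0^2e^{-2\sigma|z|}w$. By (4), for all small σ > 0,

$$\int\zeta_0^2e^{-2\sigma|z|}\big(|\nabla w|^2+w^2\big)\le C+C\int\big(J^2+|u_y|^2\big),$$

with C independent of σ. Let σ → 0. Since $|\theta_x|\le C(|J|+|w|)$ outside the square, and since (14) holds, the energy is finite. ∎

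When $r_0=0$, integrating (10) with K = ∞ over the plane shows that u has degree zero. The waves of Theorem 1 are thus nontopological, as are those computed in [HS].

## 7. Nonexistence in Theorem 1

Suppose that $k^2:=\omega+c^2/4-\lambda\ge0$, and that u solves (1) with $u-e_3$ and ∇u decaying exponentially. We use Kato's method [K].

Put $v=u_1+iu_2$. Then

$$\Delta v+|\nabla u|^2v+ic(u_3v_x-v\,\partial_xu_3)-(\lambda u_3-\omega)u_3v=0 .$$

For large |z| we have $1-u_3=\bar vv/(1+u_3)$. Hence $\phi=e^{icx/2}v$ satisfies

$$\Delta\phi+k^2\phi=\mathcal V\phi$$

there, with a complex potential 𝒱 that decays exponentially.

Use polar coordinates (ϱ,ϑ) in the plane. Let ‖·‖ be the $L^2(d\vartheta)$ norm, and let a prime denote $\partial_\varrho$. For an integer j ≥ 1, put $w=\varrho^j\phi$. Then

$$\varrho^2w''-(2j-1)\varrho w'+(j^2+k^2\varrho^2)w+w_{\vartheta\vartheta}=\varrho^2\mathcal Vw .$$

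Define

$$E_j=\varrho^2\|w'\|^2+(j^2+k^2\varrho^2-\varrho^{-1})\|w\|^2-\|w_\vartheta\|^2 .$$

Differentiation gives

$$E_j'=4j\varrho\|w'\|^2+(2k^2\varrho+\varrho^{-2})\|w\|^2+2\operatorname{Re}\big\langle(\varrho^2\mathcal V-\varrho^{-1})w,w'\big\rangle .$$

Choose $\varrho_0\ge1$, independent of j, such that $\varrho^3|\mathcal V|\le1$ for $\varrho\ge\varrho_0$. The last term is then at most $\varrho^{-2}\|w\|^2+4\|w'\|^2$ in absolute value. So $E_j'\ge0$ for $\varrho\ge\varrho_0$.

Since $E_j\to0$ at infinity, we get $E_j\le0$. Therefore

$$(j^2-1)\|\phi\|^2\le\|\phi_\vartheta\|^2\qquad\text{for all }j\ge1,\ \varrho\ge\varrho_0 .$$

Letting j → ∞ gives φ = 0, so $u=e_3$ outside a disc. By unique continuation, $u\equiv e_3$. This completes the proof of Theorem 1. ∎
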